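\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\title{A density proportional to the degree makes the frog model\\ fast on every graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the frog model spreads at linear speed on any connected graph, once the density of frogs at each vertex is a large enough absolute constant times its degree. A graph with $n$ vertices is then covered in time $O(\diam+\log^5 n)$. Trees show that the order of the density cannot be lowered.
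\end{abstract}

\section{Introduction}

The \emph{frog model} is a system of random walks on a connected, locally finite graph $G=(V,E)$ with a root $o$. Each vertex $v$ carries $\eta(v)$ particles, called frogs, and each frog has a simple random walk trajectory starting from its vertex. One extra frog is placed at $o$. All counts and trajectories are independent. The frogs at $o$ set off at time $0$. The frogs at any other vertex sleep until that vertex is visited, and then follow their trajectories in discrete time. Let $\tau(y)$ be the time of the first visit to $y$. When $G$ is finite, $\max_y\tau(y)$ is the \emph{cover time}.

Clearly $\tau(y)\geq\dist(o,y)$, and we ask when this is the true order of $\tau(y)$. On $\mathbb Z^d$ the question is settled by the shape theorems of \cite{AMP,RS}. On the $d$-ary tree with i.i.d.\ $\Poi(\mu)$ counts, the answer depends on $\mu$. Some vertices are never visited when $\mu$ is small \cite{HJJ16}, and Johnson and Junge \cite{JJ16} showed that the threshold for infinitely many visits to the root is of order $d$.

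Benjamini asked for the cover time of the $d$-ary tree of height $h$. Hermon \cite{Her} proved that it is $\Omega(h\log h)$ and $\exp(O(\sqrt h))$. Hoffman, Johnson, and Junge \cite{HJJcover} showed that the first bound is attained when $\mu$ is a large multiple of $d^2$, and the second when $\mu\leq d/100$. Their fast phase rests on a proof of linear speed on the infinite tree for $\mu\geq5d^2$ in \cite{HJJspread}, which singles out the range $d\ll\mu\ll d^2$ as its main open question.

These arguments depend on the self-similarity of the tree. Michelen and Rosenberg \cite{MR} do without it on nonamenable trees of bounded degree, but they prove recurrence and do not control time. The work on tori, expanders, and transitive graphs in \cite{BFHM,ARHS} is mainly about how long frogs must live, rather than how long the process takes. As far as we know, the existence of a fast phase on general graphs has remained open: does some density depending only on the maximum degree force the cover time to be within a polylogarithmic factor of the diameter? We show that it does, and that the density need only be proportional to the degree.

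Our assumption on the counts is that
\begin{align}\label{eq:density}
  \E(1-p)^{\eta(v)}\leq e^{-\lambda\deg(v)p}\qquad\text{for all $v\in V$ and $p\in[0,1]$.}
\end{align}
This says that $\eta(v)$ dominates $\Poi(\lambda\deg(v))$ in the generating function order used in \cite{JJ18}. It holds if $\eta(v)$ is Poisson with mean at least $\lambda\deg(v)$, or is deterministic and at least $\lambda\deg(v)$.

\begin{thm}\label{thm:main}
There are absolute constants $\lambda_0$ and $C$ such that the following holds on every connected, locally finite graph. If \eqref{eq:density} holds with $\lambda=\lambda_0$, then for every vertex $y$ and every $t\geq2\dist(o,y)$,
\[
  \P[\tau(y)>t]\leq C\exp\bigl(-t^{1/5}\bigr).
\]
\end{thm}

Nothing is assumed about the degrees, growth, or symmetry of the graph. A union bound over $y$ gives our bound on the cover time.

\begin{cor}\label{cor:cover}
Suppose that $G$ has $n$ vertices and that \eqref{eq:density} holds with $\lambda=\lambda_0$. With probability at least $1-C/n$, the cover time is at most $\max\{2\diam(G),\,(2\log n)^5\}$.
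\end{cor}

In particular, this applies to i.i.d.\ $\Poi(\mu)$ counts on any graph of maximum degree $\Delta$ when $\mu\geq\lambda_0\Delta$. Some authors leave only the extra frog at the root. That amounts to conditioning on $\eta(o)=0$, which multiplies $C$ by $e^\mu$.

The slow phase on trees at $\mu=d/100$ shows that the density in Corollary~\ref{cor:cover} is optimal up to the value of $\lambda_0$. On those trees, the corollary lowers the density at which the cover time is polynomial in the height from order $d^2$ to order $d$, though with a worse power than in \cite{HJJcover}. The polylogarithmic term is also needed. Proposition~\ref{prop:example} shows that the exponent $5$ cannot be replaced by anything less than $2$. We do not know the best exponent.

On infinite graphs, Theorem~\ref{thm:main} implies that the root is visited at a linear rate (Corollary~\ref{cor:returns}). This extends \cite[Theorem~1.2]{HJJspread} from regular trees to all graphs.

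\subsection*{Ideas of the proof}

Our starting point is the bootstrap of Johnson and Junge \cite{JJ16}. There, the number of frogs sent out by a subtree is bounded below by a Poisson mixture $\Poi(U)$, which is controlled through its void probability $\E e^{-U}$. A subtree that stays unvisited withholds its frogs. But the chance that it stays unvisited is exponentially small in the flow of frogs from its siblings, and this makes up for the loss.

We keep this trade-off and discard the tree. Call an edge a \emph{stall} if its endpoints are first visited more than one time step apart. Every stall costs a factor $e^{-\lambda}$ in probability, because no frog from its earlier endpoint stepped across it. Near a long stall, one of two things happens. Either a large flow of frogs should have crossed it, which is very costly, or this flow was cut off by other stalls, which have costs of their own. Bootstrapping this alternative through a sequence of scales turns a late visit to $y$ into a collection of stalls with large total cost.

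The difficulty is to describe the collection cheaply enough for a union bound. We find new stalls from old ones by running random walks, and we merge the resulting clusters in rounds, as in Bor\r{u}vka's spanning tree algorithm \cite{NMN}. The description then takes a bounded number of bits per unit of cost, whatever the degrees are. Random walks are used in a similar spirit to count cutsets in \cite{EST}, and harmonic measure takes the place of self-similarity in \cite{MR}.

\section{A bound on void probabilities}\label{sec:void}

The identity $\P[\Poi(U)=0]=\E e^{-U}$ applies when $U$ is independent of the frogs being counted. On a general graph the same frogs both wake new vertices and make up the flow, so we need an adaptive version. Let $G$ be finite and assume \eqref{eq:density}.

List the vertices as $v_1=o,v_2,v_3,\ldots$ in increasing order of $\tau$, breaking ties by a fixed rule. Let $\Ff_i$ be generated by the trajectory of the extra frog, by $v_1,\ldots,v_i$, and by the counts and trajectories at these vertices. The first frog to reach a nonroot vertex comes from a vertex with strictly smaller $\tau$. Hence the frogs revealed so far determine which unlisted vertex is reached first, and when.

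\begin{fact}\label{fact:explore}
Both $v_{i+1}$ and $\tau(v_{i+1})$ are $\Ff_i$-measurable. Given $\Ff_i$, the count and trajectories at $v_{i+1}$ have their original law.
\end{fact}

Write $\P_v$ for the law of simple random walk from $v$. For each $v$, let $\Gamma_v$ be a random set of trajectories starting at $v$. We call this family \emph{predictable} if $\Gamma_{v_{i+1}}$ is $\Ff_i$-measurable for each $i$. We call it \emph{avoided} if, for every $v$, none of the $\eta(v)$ frogs at $v$ has its trajectory in $\Gamma_v$. Its \emph{load} is $\sum_v\deg(v)\P_v[\Gamma_v]$.

\begin{prop}\label{prop:void}
For any predictable family and any $w\geq0$, the probability that the family is avoided and has load at least $w$ is at most $e^{-\lambda w}$.
\end{prop}

\begin{proof}
Let $p_i=\P_{v_i}[\Gamma_{v_i}]$, and let $A_i$ be the event that none of the $\eta(v_i)$ frogs at $v_i$ has its trajectory in $\Gamma_{v_i}$. By Fact~\ref{fact:explore} and \eqref{eq:density},
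\[
  \P[A_i\mid\Ff_{i-1}]\leq e^{-\lambda\deg(v_i)p_i}.
\]
Thus $\prod_{j\leq i}\mathbf 1_{A_j}e^{\lambda\deg(v_j)p_j}$ is a nonnegative supermartingale started from $1$. Apply Markov's inequality at $i=|V|$.
\end{proof}

\section{Passage times on arbitrary graphs}\label{sec:main}

Section~\ref{sec:setup} puts Proposition~\ref{prop:void} into the form we need and proves an estimate for random walk. Section~\ref{sec:simple} treats the simplest case, in which all stalls are short. The bootstrap step for long stalls is in Section~\ref{sec:step}. We iterate it in Section~\ref{sec:scales} to prove Theorem~\ref{thm:main}, and we finish with two complements in Section~\ref{sec:complements}.

\subsection{Setting up the bootstrap}\label{sec:setup}

Fix $y$ and $t\geq2\dist(o,y)$. By enlarging $C$, we may assume that $t$ is an integer and $t\geq2^{200}$. Replacing $G$ by the subgraph induced on the ball of radius $t+1$ around $o$ preserves \eqref{eq:density} and does not affect the process up to time $t$. So we may also assume that $G$ is finite. Fix a geodesic $\gamma$ from $o$ to $y$, which has at most $t/2$ edges.

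Next we choose scales. Start from $\lfloor t^{1/20}\rfloor$ and apply the map $b\mapsto\lfloor b^{1/16}\rfloor$ for as long as the result is at least $2^{10}$. List the numbers obtained as $b_1<\cdots<b_R=\lfloor t^{1/20}\rfloor$, and put $b_0=1$. Then
\begin{align}\label{eq:scales}
  b_{r-1}^{16}\leq b_r\leq(2b_{r-1})^{160}\quad\text{and}\quad b_r\geq2^{10r}\qquad\text{for $1\leq r\leq R$.}
\end{align}
Set $D_0=\ell_0=1$ and $D_{R+1}=t$, and for $1\leq r\leq R$ set
\[
  m_r=16b_r^5,\qquad \ell_r=m_r^2,\qquad D_r=b_r^{15}.
\]
We have $2^9(D_{r-1}+1)\leq b_r$. For $r=1$ this is just $b_1\geq2^{10}$, and for $r\geq2$ it follows from $2^{10}b_{r-1}^{15}\leq b_{r-1}^{16}$. Equivalently,
\begin{align}\label{eq:room}
  2b_r^4\,\ell_r(D_{r-1}+1)\leq D_r\qquad\text{for $1\leq r\leq R$.}
\end{align}

\subsubsection{Stalls and tags}

We work with the truncated visiting times
\[
  \sigma(v)=\min\bigl\{\max\{\tau(v),\lfloor t/4\rfloor\},\,t\bigr\}.
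\]
The \emph{delay} of an edge $xz$ is $|\sigma(x)-\sigma(z)|$. For $0\leq r\leq R$, an \emph{$r$-stall} is an edge with delay greater than $D_r$. From now on, a \emph{stall} means a $0$-stall.

The \emph{volume} of a set of vertices is the sum of their degrees. We call $\sigma$ \emph{regular} if every nonempty set of the form $\{v\colon\sigma(v)\leq a\}$ is connected and has volume at least $m_R$. The truncation from below is there to make this likely.

\begin{lemma}\label{lem:regular}
For an absolute constant $c>0$, the probability that $\tau(y)>t$ and $\sigma$ is not regular is at most $2\exp(-ct^{1/4})$.
\end{lemma}

\begin{proof}
A nonempty set $\{\sigma\leq a\}$ is either $V$ or the set of vertices visited by some time $a\geq\lfloor t/4\rfloor$. It is therefore connected, and it contains the range of the extra frog at time $\lfloor t/4\rfloor$. On the event in question, this range is a proper subset of $V$ with volume less than $m=m_R$.

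Let $S\neq V$ have volume less than $m$. The expected number of visits to $v\in S$ before a random walk leaves $S$ is at most $\deg(v)$ times the effective resistance from $v$ to $V\setminus S$ \cite[Chapter~2]{LP}. This resistance is at most $\dist(v,V\setminus S)\leq|S|<m$. So the walk leaves $S$ in expected time at most $m^2$.

It follows that from any starting point, the range of a walk equals $V$ or has volume at least $m$ after an expected time of at most $m^3$. By Markov's inequality, this happens within each block of $2m^3\leq2^{13}t^{3/4}$ steps with conditional probability at least $1/2$. The lemma follows by dividing the first $\lfloor t/4\rfloor$ steps into such blocks.
\end{proof}

A \emph{tag} of level $r\in\{0,\ldots,R\}$ on an edge $xz$ is a quadruple $(x,z,r,h)$, where $h$ is an integer with $0\leq h\leq2D_r$. The tag is \emph{true} if
\[
  \sigma(z)>\sigma(x)+h+\ell_r.
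\]
It \emph{forbids} a trajectory starting at $v$ if $\sigma(v)\leq\sigma(x)+h$ and the trajectory visits $z$ within $\ell_r$ steps. Given a set of tags, let $\Gamma_v$ consist of the trajectories from $v$ that are forbidden by at least one of them. The \emph{load} of the set of tags is the load of this family.

\begin{fact}\label{fact:tags}
For any deterministic set of tags, the probability that all of them are true and their load is at least $w$ is at most $e^{-\lambda w}$.
\end{fact}

\begin{proof}
The family is predictable. Indeed, if $x$ is among $v_1,\ldots,v_i$, then the condition $\sigma(v_{i+1})\leq\sigma(x)+h$ is decided by $\Ff_i$, and otherwise it holds automatically.

Suppose that a true tag $(x,z,r,h)$ forbids a trajectory from $v$. Then $\sigma(z)-\sigma(v)>\ell_r$, and so $\tau(z)-\tau(v)>\ell_r$. No frog from $v$ can have this trajectory, since it would reach $z$ by time $\tau(v)+\ell_r$. Thus the family is avoided when all the tags are true, and Proposition~\ref{prop:void} applies.
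\end{proof}

A stall $xz$ with $\sigma(x)<\sigma(z)$ has a true tag $(x,z,0,0)$, which we call its \emph{basic tag}. This tag forbids the trajectories that start at $x$ and step to $z$, which contribute $1$ to the load. Different stalls give disjoint sets of trajectories in this way.

\begin{fact}\label{fact:basic}
The basic tags of $k$ distinct stalls have load at least $k$.
\end{fact}

\subsubsection{Weights of paths}

The \emph{weight} of a path with successive vertices $u_0,\ldots,u_i$, where $i\geq1$, is $\prod_{0<j<i}\deg(u_j)^{-1}$. Paths may repeat vertices and edges. The weight equals $\deg(u_0)$ times the probability that a random walk from $u_0$ begins with the path. It is unchanged by reversing the path, and it equals the total weight of the extensions of the path by one step.

For $1\leq r\leq R$ and edges $e,e'$, let $q_r(e,e')$ be the total weight of the paths with at most $\ell_r$ edges whose first edge is $e$ and whose last edge is $e'$, in either orientation. Then
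\begin{align}\label{eq:q}
  q_r(e,e')=q_r(e',e)\qquad\text{and}\qquad\sum_{e'}q_r(e,e')\leq2\ell_r.
\end{align}

The next lemma is our source of flow. It is important that its bound does not involve the maximum degree. We allow multiple edges and loops, with a loop adding one to the degree.

\begin{lemma}\label{lem:escape}
Let $H$ be a finite connected multigraph with a vertex $\partial$, and suppose that the other vertices have volume at least $m$, a positive integer. Let $n_i$ be the total weight of the paths with $i$ edges that start at $\partial$ and do not return to it. Then
\[
  \sum_{i=1}^{m^2}n_i\geq\frac m8.
\]
\end{lemma}

\begin{proof}
Let $\ell=m^2$ and $\beta=\ell/(\ell+1)$. Let $\phi(v)=\E_v\beta^T$, where $T$ is the hitting time of $\partial$. Reversing paths gives
\[
  \Phi:=\sum_{v\neq\partial}\deg(v)\phi(v)=\sum_{i\geq1}\beta^in_i.
\]
The sequence $n_i$ is nonincreasing and $\beta^\ell\leq1/2$, so $\Phi\leq2\sum_{i\leq\ell}n_i$. It remains to show that $\Phi\geq m/4$.

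For $v\neq\partial$, the sum of $\phi(u)-\phi(v)$ over the edges $vu$ at $v$ equals $\deg(v)\phi(v)/\ell$. Since $\phi(\partial)=1$, summation by parts gives
\begin{align}\label{eq:energy}
  \sum_{uv\in E(H)}\bigl(\phi(u)-\phi(v)\bigr)^2=\frac1\ell\sum_{v\neq\partial}\deg(v)\phi(v)\bigl(1-\phi(v)\bigr)\leq\frac\Phi\ell.
\end{align}
Grow a connected set from $\partial$ one vertex at a time, until the added vertices have volume at least $m$. At most $m$ vertices are added. If $\phi\geq1/2$ on all of them, then $\Phi\geq m/2$. Otherwise $\phi$ drops by at least $1/2$ along a simple path with at most $m$ edges. By Cauchy--Schwarz, the left side of \eqref{eq:energy} is then at least $1/(4m)$, and $\Phi\geq m/4$.
\end{proof}

\subsection{The simplest case: bounded delays}\label{sec:simple}

If $\tau(y)>t$, then $\sigma(y)-\sigma(o)\geq3t/4$. The edges of $\gamma$ that are not stalls have total delay at most $t/2$. Hence
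\begin{align}\label{eq:late}
  \text{if $\tau(y)>t$, then the stalls on $\gamma$ have total delay at least $t/4$.}
\end{align}

Suppose for a moment that no edge of $\gamma$ has delay more than some constant $D$. Then $\gamma$ contains at least $t/(4D)$ stalls, and there are at most $3^{t/2}$ possibilities for their set of basic tags. By Facts~\ref{fact:tags} and~\ref{fact:basic}, this scenario has probability at most $3^{t/2}e^{-\lambda t/(4D)}$, which is exponentially small in $t$ when $\lambda$ is large.

The real danger is a few stalls with long delays. Their basic tags carry too little load, so we must look for more load away from $\gamma$.

\subsection{The bootstrap step}\label{sec:step}

The following lemma says that a small set of edges containing a long stall either leads quickly to a new stall or blocks a large flow. It is a deterministic statement about $\sigma$.

\begin{lemma}\label{lem:step}
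Suppose that $\sigma$ is regular and $1\leq r\leq R$. Let $F$ be a set of fewer than $b_r^4$ edges that contains an $r$-stall, and let $F'$ be the set of $(r-1)$-stalls not in $F$. There is a nonempty set $F^\times\subseteq F$ of $(r-1)$-stalls for which at least one of the following holds.
\begin{enumerate}[(i)]
\item\label{i:link} $\displaystyle\sum_{e\in F^\times}\sum_{e'\in F'}q_r(e,e')\geq\frac1{16m_r}$.
\item\label{i:tag} There are true tags of level $r$, one on each edge of $F^\times$, and a set $\Pp$ of paths with total weight at least $b_r^5$, such that these tags forbid every trajectory that begins with a path in $\Pp$. Each path in $\Pp$ has its last edge in $F^\times$ and no earlier edge in $F^\times\cup F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D_r$, $D'=D_{r-1}$, $\ell=\ell_r$, $m=m_r$, and $g=\ell(D'+1)$. Among the $r$-stalls $x_0z_0\in F$, labeled so that $\sigma(x_0)<\sigma(z_0)$, choose one with $\sigma(x_0)$ smallest.

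By \eqref{eq:room}, the interval $(\sigma(x_0),\sigma(x_0)+D]$ contains $2b_r^4$ disjoint intervals of the form $(a,a+g]$ with $a$ an integer. The edges of $F$ have fewer than $2b_r^4$ endpoints. We can therefore fix one of these intervals so that
\begin{align}\label{eq:gap}
  \text{no endpoint $v$ of an edge in $F$ has $\sigma(v)\in(a,a+g]$.}
\end{align}
Let $F^\times$ consist of the edges $xz\in F$ with $\sigma(x)\leq a$ and $\sigma(z)>a+g$. These are $(r-1)$-stalls, and $x_0z_0$ is one of them.

Each such edge satisfies $a-\sigma(x)\leq D$. This is clear if $\sigma(x)\geq\sigma(x_0)$. Otherwise $xz$ is not an $r$-stall, by the choice of $x_0$, and so $a-\sigma(x)<\sigma(z)-\sigma(x)\leq D$. Thus $h=a+\ell D'-\sigma(x)$ lies in $[0,2D]$, and $(x,z,r,h)$ is a tag. It is true, because $\sigma(x)+h+\ell=a+g$. Together, these tags forbid every trajectory that starts in
\[
  U=\{v\colon\sigma(v)\leq a+\ell D'\}
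\]
and visits the later endpoint of an edge of $F^\times$ within $\ell$ steps.

Now form a multigraph $H$ on $U\cup\{\partial\}$. Keep the edges of $G$ inside $U$. Each edge of $F^\times$ has exactly one endpoint in $U$, and we join that endpoint to $\partial$. Replace every other edge leaving $U$ by a loop. The vertices of $U$ have the same degrees in $H$ as in $G$. Since $\sigma$ is regular, Lemma~\ref{lem:escape} applies to $H$. So the paths from $\partial$ that have at most $\ell$ edges and do not return have total weight at least $m/8=2b_r^5$. Call such a path \emph{clean} if none of its edges comes from $F'$.

We claim that a clean path uses no loops. Its first edge leads to a vertex with $\sigma\leq a$. Suppose that after $j<\ell$ further steps it is at a vertex $v$ with $\sigma(v)\leq a+jD'$, and that its next step comes from the edge $vv'$ of $G$. This edge is in neither $F^\times$ nor $F'$. If it is in $F$, then \eqref{eq:gap} gives first $\sigma(v)\leq a$ and then $\sigma(v')\leq a$. If it is not in $F$, then its delay is at most $D'$. In both cases $\sigma(v')\leq a+(j+1)D'$. Hence $v'\in U$, and the claim follows by induction.

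Clean paths are therefore paths in $G$, with the same weights. If their total weight is at least $b_r^5$, then \ref{i:tag} holds with $\Pp$ the set of their reversals.

Otherwise, the paths that are not clean have total weight at least $b_r^5$. Cut each of them just after its first edge from $F'$. The part before that edge is clean, so the result is a path in $G$ that starts with an edge of $F^\times$ and ends with an edge of $F'$. The extensions of a cut path to any given length have total weight at most its own, and there are at most $\ell$ possible lengths. So the sum in \ref{i:link} is at least $b_r^5/\ell=1/(16m)$.
\end{proof}

\subsection{Bootstrapping across scales}\label{sec:scales}

We first describe the objects in our union bound. A \emph{certificate} is a forest whose nodes are edges of $G$, together with a set of tags on its nodes. We call the edges of the forest \emph{links}. Each link has a level in $\{1,\ldots,R\}$, and each tree has a distinguished node, its \emph{base}, which lies on $\gamma$. For a certificate $f$, let
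\[
  \pi(f)=\prod_{r=1}^R\ \prod_{\text{links $\{e,e'\}$ of level $r$}}2^9b_r^9\,q_r(e,e').
\]

For $0\leq\rho\leq R$ and an integer $w\geq1$, let $\Cc(\rho,w)$ be the set of certificates that have
\begin{itemize}
\item[--] at most $w$ nodes and at most $w/b_\rho$ trees, and
\item[--] for each $1\leq r\leq R$, at most $w/b_{r-1}$ links of level $r$ and at most $w/b_r$ tags of level $r$.
\end{itemize}
Finally, put
\[
  \alpha_\rho=\frac1{2^{\rho+3}D_{\rho+1}}\qquad\text{and}\qquad w_\rho=\max\{b_R^4,\,\alpha_\rho t\}.
\]

Lemma~\ref{lem:exist} shows that a late visit to $y$ produces true certificates with large load and total $\pi$-mass at least one. Lemma~\ref{lem:count} bounds the $\pi$-mass of all certificates in $\Cc(\rho,w)$.

\begin{lemma}\label{lem:exist}
If $\tau(y)>t$ and $\sigma$ is regular, then
\[
  \sum_{\rho=0}^R\ \sum_{w\geq w_\rho}\ \sum_{f\in\Cc(\rho,w)}\pi(f)\,\ind{\text{the tags of $f$ are true and have load at least $w/3$}}\geq1.
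\]
\end{lemma}

\begin{proof}
Fix $\sigma$. By \eqref{eq:late}, there is a $\rho\in\{0,\ldots,R\}$ such that the edges of $\gamma$ with delay in $(D_\rho,D_{\rho+1}]$ have total delay at least $t/2^{\rho+3}$. Thus $\gamma$ contains at least $\alpha_\rho t$ edges that are $\rho$-stalls.

We use auxiliary randomness to group all the stalls of $G$ into clusters, each a tree of links.
\begin{description}
\item[Round $0$] Every stall forms a cluster by itself and receives its basic tag.
\item[Round $r$, for $r=1,\ldots,R$] Call a cluster \emph{$r$-large} if it has at least $b_r^4$ nodes or carries a tag of level $r$. As long as some cluster contains an $r$-stall and is not $r$-large, select such a cluster $F$ by a fixed rule and apply Lemma~\ref{lem:step} to it. If \ref{i:link} holds, choose $(e,e')\in F^\times\times F'$ with probability proportional to $q_r(e,e')$, and merge $F$ with the cluster of $e'$ by a link $\{e,e'\}$ of level $r$. Otherwise, give $F$ the tags from \ref{i:tag}.
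\end{description}
Every round terminates, since there are finitely many stalls. We regard all clusters as $0$-large. Then at the end of any round $r$, every $r$-stall lies in an $r$-large cluster.

Let $f$ be the certificate made up of the final clusters that contain a $\rho$-stall on $\gamma$, each based at the first such stall. All its tags are true. Let $\Lambda\geq1$ be their load, and let $w=\lceil2\Lambda\rceil\leq3\Lambda$. We will show that
\begin{align}\label{eq:two.claims}
  f\in\Cc(\rho,w)\text{ with }w\geq w_\rho,
\end{align}
and that the procedure outputs any given certificate $f$ with probability at most $\pi(f)$. These probabilities sum to one, so the lemma will follow.

We start with \eqref{eq:two.claims}. By Fact~\ref{fact:basic}, $f$ has at most $\Lambda$ nodes. Next, consider the clusters inside $f$ that are given tags in a fixed round $r\geq1$. They are disjoint, since no cluster carrying a tag of level $r$ is selected again in that round. Each comes with a set of paths $\Pp$.

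None of these paths is an initial segment of another. For two paths from the same cluster, this is because a path ends when it first uses $F^\times$. For paths from different clusters, the last edge of one is an $(r-1)$-stall outside the cluster of the other, which the other never uses. The corresponding sets of forbidden trajectories are therefore disjoint, and each of these clusters contributes at least $b_r^5$ to $\Lambda$. So there are at most $\Lambda/b_r^5$ of them.

Two bounds follow. First, $f$ has at most $b_r^4\cdot\Lambda/b_r^5\leq w/b_r$ tags of level $r$. Second, the number of $r$-large clusters inside $f$ at the end of round $r$ is at most
\begin{align}\label{eq:large}
  \frac\Lambda{b_r^4}+\frac\Lambda{b_r^5}\leq\frac w{b_r}.
\end{align}
The bound $w/b_r$ holds for $r=0$ as well.

Both ends of a link of level $r$ are $(r-1)$-stalls. These links thus form a forest on the $(r-1)$-large clusters present at the end of round $r-1$. By \eqref{eq:large}, $f$ has at most $w/b_{r-1}$ of them. Similarly, each tree of $f$ contains a $\rho$-large cluster from the end of round $\rho$, so $f$ has at most $w/b_\rho$ trees. This shows that $f\in\Cc(\rho,w)$.

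Since $f$ contains all the $\rho$-stalls on $\gamma$, we have $\Lambda\geq\alpha_\rho t$. If $\rho<R$, then $\alpha_\rho t\geq b_R^5/2^{R+2}\geq b_R^4$ by \eqref{eq:scales}. If $\rho=R$, then $f$ contains an $R$-large cluster, and again $\Lambda\geq b_R^4$. This proves \eqref{eq:two.claims}.

It remains to bound the probability of a given output $f$. For each link of $f$, specify which of its ends was in the selected cluster when the link was made, and how many nodes that cluster had. A link of level $r$ has at most $2b_r^4$ specifications. Fix one for every link.

Say that a link $\{e,e'\}$ of level $r$, specified by the end $e$ and the size $j$, is \emph{due} at a step of round $r$ if the selected cluster contains $e$ and has $j$ nodes. A link is due at most once, because the selected cluster then either grows or becomes $r$-large. When it is due, its conditional probability of being made is at most $16m_rq_r(e,e')$, by Lemma~\ref{lem:step}\ref{i:link}. If two links are due at the same step, they cannot both be made.

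By successive conditioning, the probability that all links of $f$ are made as specified is at most the product of the numbers $16m_rq_r(e,e')$. Since $2b_r^4\cdot16m_r=2^9b_r^9$, summing over the specifications gives the bound $\pi(f)$.
\end{proof}

\begin{lemma}\label{lem:count}
There is an absolute constant $C_1$ such that for all $\rho$ and $w$,
\[
  \sum_{f\in\Cc(\rho,w)}\pi(f)\leq\exp(C_1w+\alpha_\rho t).
\]
\end{lemma}

\begin{proof}
Define $\theta(f)$ as a product with a factor $e^{-8}$ for each node of $f$, a factor $b_r^{-22}$ for each link or tag of level $r$, and a factor $\alpha_\rho$ for each tree. We first show that
\begin{align}\label{eq:generating}
  \sum_f\pi(f)\theta(f)\leq\exp(\alpha_\rho t),
\end{align}
where the sum is over all certificates.

An edge has at most $6b_r^{15}$ possible tags of level $r$. The factors of all possible tags on it thus sum to at most $6\sum_{r\geq0}b_r^{-7}\leq7$. So the sum over all sets of tags on one node contributes at most $e^7$. By \eqref{eq:q}, the possible links at a node $e$ have total contribution
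\[
  \sum_{r=1}^R\sum_{e'}b_r^{-22}\cdot2^9b_r^9\,q_r(e,e')\leq\sum_{r=1}^R2^{18}b_r^{-3}\leq1.
\]
Let $Y_j$ be the maximum, over all edges $e$ of $G$, of the sum of $\pi\theta$ over single trees of height at most $j$ based at $e$, leaving out the factor $\alpha_\rho$. Put $Y_{-1}=0$. Decomposing a tree at its base and using $1+x\leq e^x$ gives
\[
  Y_j\leq e^{-8}\cdot e^7\cdot\exp(Y_{j-1}).
\]
Hence $Y_j\leq1$ for all $j$. Each of the at most $t$ edges of $\gamma$ is the base of at most one tree, so the sum in \eqref{eq:generating} is at most $(1+\alpha_\rho)^t$. This proves \eqref{eq:generating}.

If $f\in\Cc(\rho,w)$, then
\[
  -\frac{\log\theta(f)}w\leq8+\frac{\log(1/\alpha_\rho)}{b_\rho}+22\sum_{r=1}^R\Bigl(\frac1{b_{r-1}}+\frac1{b_r}\Bigr)\log b_r.
\]
By \eqref{eq:scales} and the bound $t<(b_R+1)^{20}$, we have $\log b_r\leq160\log(2b_{r-1})$, and $\log(1/\alpha_\rho)$ is at most an absolute constant times $\log(2b_\rho)$. Since $b_r\geq2^{10r}$, the right side is bounded by an absolute constant $C_1$. Combining this with \eqref{eq:generating} completes the proof.
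\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda=\lambda_0=3(C_1+4)$. Take expectations in Lemma~\ref{lem:exist}, and apply Fact~\ref{fact:tags} to the tags of each certificate. By Lemma~\ref{lem:count} and the inequality $\alpha_\rho t\leq w_\rho$,
\begin{align*}
  \P[\tau(y)>t\text{ and $\sigma$ is regular}]
  &\leq\sum_{\rho=0}^R\ \sum_{w\geq w_\rho}e^{(C_1+1)w}e^{-\lambda_0w/3}\\
  &\leq2(R+1)\exp\bigl(-3b_R^4\bigr).
\end{align*}
Since $R+1\leq b_R$ and $2b_R^4\geq t^{1/5}$, this is at most $2\exp(-t^{1/5})$. Adding the bound from Lemma~\ref{lem:regular} proves the theorem.
\end{proof}

\subsection{Returns to the root and a lower bound}\label{sec:complements}

We now take $\eta(v)\sim\Poi(\lambda\deg(v))$. Let $N_t$ be the number of visits to $o$ by awake frogs up to time $t$, counted with multiplicity.

\begin{cor}\label{cor:returns}
If $G$ is infinite and $\lambda\geq\lambda_0$, then $\P[N_t\geq\lambda\deg(o)t/4]\to1$ as $t\to\infty$.
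\end{cor}

\begin{proof}
Let $s=\lfloor t/3\rfloor$. Let $Z$ count the visits to $o$ during steps $1,\ldots,s$ of the trajectories of all frogs other than the extra one, whether or not they wake. By reversibility, $\E Z=\lambda\deg(o)s$.

Let $g_s$ be the expected number of visits to $o$ at times $0,\ldots,s$ by a random walk from $o$. As $G$ is infinite, $g_s=o(s)$. By the Markov property, the second moment of one trajectory's contribution to $Z$ is at most $2g_s$ times its mean. The counts are Poisson, so the variance of $Z$ is at most $2g_s\E Z$. Hence $Z/\E Z\to1$ in probability.

A frog that contributes to $Z$ starts at some $v$ with $\dist(o,v)\leq s$, and its contribution is included in $N_t$ if $\tau(v)\leq2s$. The time $\tau(v)$ is independent of the frogs at $v$. By Theorem~\ref{thm:main}, the part of $Z$ not included in $N_t$ has mean $o(\E Z)$. Markov's inequality finishes the proof.
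\end{proof}

Last, we show that no density makes the cover time of order $\diam(G)+\log^\kappa n$ on all graphs if $\kappa<2$.

\begin{prop}\label{prop:example}
For every $\lambda>0$, there are $c>0$ and graphs of maximum degree $3$ with $n\to\infty$ vertices and diameter $o(\log^2n)$ whose cover time is at least $c\log^2n$ with probability tending to one.
\end{prop}

\begin{proof}
Attach a path of length $\lceil h^{7/4}\rceil$ to each leaf of the binary tree of height $h$, keeping the same root. Then $\log n$ is of order $h$, and the diameter is $O(h^{7/4})$. Let $s=\lfloor\epsilon h^2\rfloor$ for a small constant $\epsilon>0$. If the graph is covered by time $s$, then the tip of every attached path lies in the first $s$ steps of some trajectory.

By Azuma's inequality, a given trajectory crosses an entire attached path in its first $s$ steps with probability $\exp(-\Omega(h^{3/2}))$. The expected number of frogs is $e^{O(h)}$, so with probability tending to one, none does so.

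Now count, for each tip, the frogs that start on its path and reach it within $s$ steps without touching the binary tree. These counts are independent and Poisson. A walk from the end of a half-line avoids returning for $i$ steps with probability $O(i^{-1/2})$. Reversing paths shows that each count has mean $O(\lambda\sqrt s)$, which is at most $h/2$ for small $\epsilon$. The probability that all $2^h$ counts are positive is then at most $(1-e^{-h/2})^{2^h}$, which tends to zero.
\end{proof}

\end{document}
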